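\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\p}{\mathbb P}
\newcommand{\rat}{\dashrightarrow}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Nef}{Nef}
\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Set-Up}
\newtheorem{remark}[theorem]{Remark}

\title{A numerical characterisation of dominant rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Cremona groups; Picard--Manin space; unirationality; nef classes; multidegrees}
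\subjclass[2020]{14E05, 14E07, 14E08, 14C17}

\begin{document}

\begin{abstract}
We consider the cone of nef classes on all birational models of a complex variety of dimension $n\ge3$. We prove that any map between two such cones which preserves intersection numbers is, up to a scalar and an embedding of the ground field, the pull-back by a dominant rational map. The map is not assumed to be linear or surjective. For a variety $X$ defined over $\Qb$, we also produce a single homology class in a product of projective lines such that every subvariety representing a multiple of it dominates a Galois conjugate of $X$. As a consequence we obtain numerical criteria for unirationality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cremona groups and the Picard--Manin space}

Let $X$ be a complex projective variety of dimension $n$. Its \emph{Picard--Manin space} is the direct limit
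\[
N(X)=\varinjlim N^1(X')
\]
of the real N\'eron--Severi spaces of all smooth projective models $X'\to X$. It carries an $n$-linear intersection form and a cone $\Nef(X)$ of nef classes, both preserved by $\Bir(X)$; see \cite{BFJ09,DF22}.

For $n=2$ this representation is the main tool in the study of the Cremona group, and it gave the proof that $\Bir(\p^2)$ is not simple \cite{CL13}. In higher dimension the non-simplicity was obtained by Blanc, Lamy and Zimmermann from the Sarkisov programme \cite{BLZ21}. Their method also revealed that the abstract group is not rigid: Zikas used it to construct automorphisms of $\Bir(\p^3)$ that do not come from geometry \cite{Zik23}.

We show that the Picard--Manin space behaves in the opposite way. It is flexible in dimension $2$, but from dimension $3$ on it is rigid enough to recognise all dominant rational maps, birational or not.

\subsection{Dominant maps}

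Let $X$ and $Y$ be varieties of the same dimension $n$. We call \emph{similarity of ratio} $\kappa>0$ any map of sets $\Phi\colon\Nef(X)\to\Nef(Y)$ such that
\[
\Phi(a_1)\cdots\Phi(a_n)=\kappa\; a_1\cdots a_n
\qquad\text{for all } a_1,\dots,a_n\in\Nef(X).
\]
There are three evident sources of similarities. One can multiply by a positive scalar, or pull back by a dominant rational map. One can also choose a field embedding $\tau\colon\C\to\C$, not necessarily surjective, and send a class $a$ to its base change $a^\tau$ on $X^\tau=X\times_{\C,\tau}\C$. Our first result says that there is nothing else.

\begin{maintheorem}\label{thm:A}
Let $X,Y$ be complex projective varieties of dimension $n\ge3$, and let $\Phi\colon\Nef(X)\to\Nef(Y)$ be a similarity of ratio $\kappa$. Then there exist a field embedding $\tau\colon\C\to\C$, a dominant rational map $f\colon Y\rat X^\tau$ and a real number $c>0$ such that
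\[
\Phi(a)=c\,f^*(a^\tau)\qquad\text{for all } a\in\Nef(X).
\]
The triple $(\tau,f,c)$ is unique, and $c^n\deg f=\kappa$.
\end{maintheorem}

The hypothesis involves neither the canonical class nor the effectivity of any divisor. The statement is false for $n=2$, even when $X=Y=\p^2$ (see \S\ref{sec:surfaces}).

\subsection{A single homology class}

Theorem~\ref{thm:A} uses infinitely many classes. Over $\Qb$, finitely many rational functions are enough, and the same ones work for maps of every degree. An $n$-dimensional subvariety of $(\p^1)^N$ has a class in $H_{2n}((\p^1)^N,\Z)$, whose coordinates are the degrees of its projections to the products of $n$ factors.

\begin{maintheorem}\label{thm:B}
Let $X$ be a variety of dimension $n\ge3$ defined over $\Qb$. There exist an integer $N$ and a class $\xi\in H_{2n}((\p^1)^N,\Z)$ with the following properties.
\begin{enumerate}
\item The class $\xi$ is represented by a subvariety birational to $X$.
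\item Every irreducible complex subvariety of $(\p^1)^N$ whose class is a positive rational multiple of $\xi$ dominates a Galois conjugate of $X$.
\end{enumerate}
\end{maintheorem}

In a product of two projective spaces, Huh determined which classes have a multiple represented by an irreducible subvariety \cite{Huh12}. Theorem~\ref{thm:B} shows that with more factors, the ray spanned by a class can encode any birational type over $\Qb$ of dimension at least $3$.

\subsection{Unirationality}

The results of \cite{BLZ21} apply to many conic bundles which are far from rational. It is a classical open problem whether a conic bundle over $\p^2$, or any rationally connected complex variety, can fail to be unirational; see \cite{DJR26} for recent progress. The two theorems above translate unirationality into a question about intersection numbers.

\begin{maintheorem}\label{thm:C}
A complex projective variety $X$ of dimension $n\ge3$ is unirational if and only if there is a map $\Nef(X)\to\Nef(\p^n)$ that preserves intersection numbers. If $X$ is defined over $\Qb$, this holds if and only if some positive multiple of the class $\xi$ of Theorem~\ref{thm:B} is represented by a unirational subvariety.
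\end{maintheorem}

We stress that this is only a criterion. We do not produce a rationally connected variety that fails it, and the classical problem remains open.

\subsection{Earlier reconstruction theorems}

Function fields are known to be determined by Milnor $K$-theory \cite{BT09,CP21}, by mixed Hodge structures \cite{Top17} and by Galois groups \cite{OAI26}. Varieties can also be recovered from their Zariski topology \cite{KLOS23,CO26}. For non-invertible homomorphisms of multiplicative groups we refer to \cite{BT09,BRT19}. In these works the given data contain, in some form, either the functions or the subvarieties. A numerical class contains neither: a nef class of square zero need not come from any map to a curve.

The closest results to ours are those of Evans and Hrushovski \cite{EH91,EH95} and Gismatullin \cite{Gis08}. They show that in transcendence degree at least $5$, an isomorphism between the geometries of algebraic dependence comes from an isomorphism of fields. For embeddings of geometries this is false (Remark~\ref{rem:linear}), and we need intersection numbers to rule out the counterexamples.

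\subsection{Overview of the strategy}

In Section~\ref{sec:pencils} we prove that a similarity sends the class of a pencil to a multiple of the class of a pencil. We project $X$ to a plane and blow up fibres. By the Hodge index theorem, the images of the exceptional classes have centres of codimension $2$ in $Y$. Since $k^2$ fibres can be blown up inside a nef class of degree about $k$, these centres cannot all lie on one divisor. The comparison of $k^2$ with $k$ is familiar from Nagata's work on plane curves \cite{Nag59}. We get covering families of subvarieties, and they sweep out the required pencil.

In Section~\ref{sec:field} we attach to each function $x$ on $X$ the line of $1$-forms on $Y$ defining the corresponding pencil. The use of differentials to represent algebraic dependence goes back to Ingleton \cite{Ing71}. Addition and multiplication of functions each give a preferred generator of this line, playing the roles of $dx$ and $dx/x$. Their ratio turns out to be a field homomorphism. This is an elementary substitute for the group configurations used in \cite{EH91}. The main theorems are deduced in Section~\ref{sec:proofs}.

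\section{Preliminaries}

Varieties are irreducible, projective and defined over $\C$, unless otherwise stated.

\subsection{Nef classes}\label{sec:nef}

We refer to \cite{Laz04} for the basic facts. Let $a_1,\dots,a_r$ be nef classes, and let $h$ be nef and big. If $a_1\cdots a_r\cdot h^{n-r}=0$, then the product of $a_1\cdots a_r$ with any $n-r$ classes vanishes. Indeed, for $b$ nef and $\varepsilon>0$ small the class $h-\varepsilon b$ is pseudo-effective, so the factors $h$ can be replaced one at a time by arbitrary nef classes. In this situation we write $a_1\cdots a_r\equiv0$.

We say that a class is \emph{trivial} on a subvariety $Z$ if its restriction to $Z$ is numerically trivial. By the above, a nef class $a$ is trivial on $Z$ as soon as $a\cdot h^{\dim Z-1}\cdot Z=0$ for some nef class $h$ which is big on $Z$.

We use the Hodge index theorem in two forms.
\begin{itemize}
\item[(H1)] If $h_3,\dots,h_n$ are nef, the form $(u,v)\mapsto u\cdot v\cdot h_3\cdots h_n$ is negative semidefinite on the orthogonal of any class of positive square.
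\item[(H2)] If $A$ is ample on a smooth variety $V$, the form $u\cdot v\cdot A^{\dim V-2}$ on $N^1(V)$ has signature $(1,\rho(V)-1)$. So two non-zero orthogonal classes of non-negative square are proportional and have square zero.
\end{itemize}

The next statement is the equality case of the Khovanskii--Teissier inequalities.

\begin{theorem}[{\cite[Theorem D]{BFJ09}}]\label{thm:BFJ}
Two nef and big classes $a,b$ are proportional if and only if the concave sequence $i\mapsto\log(a^i\cdot b^{n-i})$ is affine. In particular, $a^n=b^n=a\cdot b^{n-1}$ implies $a=b$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.1]{Tot00}}]\label{thm:Totaro}
On a smooth variety, three pairwise disjoint prime divisors with proportional numerical classes are supports of fibres of a morphism onto a curve, and their classes are proportional to the class of a fibre.
\end{theorem}

\begin{lemma}\label{lem:linear}
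A similarity $\Phi$ extends to a linear map $N(X)\to N(Y)$, which multiplies all intersection numbers by $\kappa$.
\end{lemma}

\begin{proof}
Let $a,b$ be nef and $s,t\ge0$, with $sa+tb$ big. All the mixed products of $\Phi(sa+tb)$ and $s\Phi(a)+t\Phi(b)$ are equal to $\kappa(sa+tb)^n>0$. By Theorem~\ref{thm:BFJ} these two classes coincide. Now fix $h$ nef and big. For all nef $a,b$ and $s,t\ge0$ we get
\[
\Phi(sa+tb)+\Phi(h)=\Phi(sa+tb+h)=s\Phi(a)+\Phi(tb+h)=s\Phi(a)+t\Phi(b)+\Phi(h).
\]
The result follows, since $\Nef(X)$ spans $N(X)$.
\end{proof}

\subsection{Exceptional classes}\label{sec:exc}

Let $Y$ be smooth. Each $e\in N(Y)$ is uniquely a sum $e=e_Y+F$, where $e_Y\in N^1(Y)$ and $F$ is an exceptional $\R$-divisor on some model $\pi\colon Y'\to Y$. The product of $F$ with $n-1$ classes of $N^1(Y)$ is zero. If $F,G$ are exceptional and $b_i\in N^1(Y)$, the projection formula gives
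\begin{equation}\label{eq:local}
F\cdot G\cdot b_1\cdots b_{n-2}=\sum_Z (F\cdot G)_Z\;(b_1\cdots b_{n-2}\cdot Z).
\end{equation}
Here $Z$ runs over the subvarieties of codimension $2$ in $Y$, and $(F\cdot G)_Z$ is the intersection number over the two-dimensional regular local ring $\mathcal O_{Y,Z}$. We always have $(F\cdot F)_Z\le0$.

Let $\mu_Z(F)$ be the coefficient of $F$ along the divisor obtained by blowing up the generic point of $Z$. Suppose that $-F$ is $\pi$-nef. By the Negativity Lemma \cite[Lemma 3.39]{KM98}, $F$ is effective and its support is a union of fibres of $\pi$. Hence $\mu_Z(F)\ge0$, with strict inequality whenever $(F\cdot F)_Z\ne0$.

\begin{lemma}\label{lem:bezout}
Let $\theta=\theta_Y-F$ be a nef class, with $\theta_Y\in N^1(Y)$ and $F$ exceptional. Let $h\in N^1(Y)$ be nef and let $B\subset Y$ be a reduced divisor. Then
\[
\sum_{Z\subset B}\mu_Z(F)\,(h^{n-2}\cdot Z)\le\theta_Y\cdot B\cdot h^{n-2}.
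\]
\end{lemma}

\begin{proof}
Let $I$ be the ideal of the union of the finitely many $Z\subset B$ with $\mu_Z(F)\neq0$. Choose the model $Y'$ so that $I\mathcal O_{Y'}=\mathcal O(-G)$. Then $\pi^*B-G$ is effective, so
\[
0\le\theta\cdot(\pi^*B-G)\cdot h^{n-2}=\theta_Y\cdot B\cdot h^{n-2}+F\cdot G\cdot h^{n-2}.
\]
For each of these $Z$, the divisor $G$ is, over $\mathcal O_{Y,Z}$, the total transform of the first exceptional curve. So $(F\cdot G)_Z=-\mu_Z(F)$, and we conclude by \eqref{eq:local}.
\end{proof}

\subsection{Pencils}\label{sec:pencilclasses}

For a non-constant function $x\in\C(X)$, we denote by $P_x\in\Nef(X)$ the class of a fibre of $x\colon X\rat\p^1$. We say that functions are \emph{independent} if they are algebraically independent over the ground field. If $x$ and $y$ are dependent, then $P_x$ and $P_y$ are proportional. For $h$ nef and big and $r\le n$,
\begin{equation}\label{eq:indep}
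x_1,\dots,x_r\text{ are independent}\iff P_{x_1}\cdots P_{x_r}\cdot h^{n-r}>0.
\end{equation}
We write $\deg(x_1,\dots,x_n)=P_{x_1}\cdots P_{x_n}$. For independent functions this is the degree of $\C(X)$ over $\C(x_1,\dots,x_n)$.

\section{Similarities preserve pencils}\label{sec:pencils}

In this section $n\ge3$ and $\Phi$ is a similarity from $X$ to $Y$, extended linearly. We write $\hat a=\Phi(a)$.

\begin{proposition}\label{pro:pencils}
For each non-constant $x\in\C(X)$, there is a non-constant $x'\in\C(Y)$ such that $\hat P_x$ is a positive multiple of $P_{x'}$.
\end{proposition}

\begin{setup}
Complete $x=x_1$ to a transcendence basis $x_1,\dots,x_n$, and put $P_i=P_{x_i}$. Fix a nef and big class $h$ on $X$; then $\hat h$ is nef and big, so $\hat P_i^2\equiv0$. For $j=2,3$, let $\ell_j\in\Nef(X)$ be the pull-back of a line under
\[
\rho_j=[1:x_1:x_j]\colon X\rat\p^2.
\]
Replacing $Y$ by a model, we assume that it is smooth and that $\hat h$, $\hat\ell_2$, $\hat\ell_3$ and all the $\hat P_i$ lie in $N^1(Y)$. We fix a very ample divisor $A$ on $Y$.
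\end{setup}

\begin{lemma}\label{lem:cover}
For $j=2,3$, there is an irreducible algebraic family of codimension~$2$ subvarieties of $Y$, with dense union, on which $\hat P_1$ and $\hat P_j$ are trivial.
\end{lemma}

\begin{proof}
Put $\ell=\ell_j$ and $m=P_1+P_j$. For $s\in\C^2\subset\p^2$, let $e_s\in N(X)$ be the pull-back under $\rho_j$ of the exceptional class of the blow-up of $s$. Consider the two forms on $N(Y)$
\[
q(u,v)=u\cdot v\cdot\hat h^{n-2},\qquad q_1(u,v)=u\cdot v\cdot\hat m\cdot\hat h^{n-3}.
\]
Set $\nu=\kappa\,\ell^2\cdot h^{n-2}>0$. Computing on $\p^2$ we find, for $s\ne t$,
\[
q(\hat m,\hat m)=2\nu,\quad q(\hat e_s,\hat m)=0,\quad q(\hat e_s,\hat e_s)=-\nu,\quad q(\hat e_s,\hat e_t)=0.
\]
Moreover $q_1(\hat e_s,\hat e_s)=0$, since a product of three classes coming from a surface vanishes. Write $\hat e_s=g_s+F_s$ with $g_s\in N^1(Y)$ and $F_s$ exceptional. As $\ell-e_s$ is nef, so is $\hat\ell-\hat e_s$. Hence $-F_s$ is nef over $Y$.

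\emph{Step 1: construction of the subvarieties.}
By (H1), the form $-q$ is positive semidefinite on the orthogonal of $\hat m$. There the $\hat e_s$ are pairwise orthogonal and have the same norm. Bessel's inequality shows that for each $v\in N^1(Y)$, the number $q(\hat e_s,v)=q(g_s,v)$ vanishes for all but countably many $s$. Since $N^1(Y)$ has finite dimension, there is a countable set $\Sigma\subset\C^2$ such that
\begin{equation}\label{eq:radical}
q(g_s,v)=0\qquad\text{for all } s\notin\Sigma\text{ and all } v\in N^1(Y).
\end{equation}
For $s\notin\Sigma$ we thus have $q(F_s,F_s)=-\nu$. By \eqref{eq:local} there is a subvariety $Z_s\subset Y$ of codimension $2$ with
\[
(F_s\cdot F_s)_{Z_s}<0\qquad\text{and}\qquad\hat h^{n-2}\cdot Z_s>0.
\]
In particular $\mu_{Z_s}(F_s)>0$.

We have $q_1(\hat h,\hat h)>0$ and $q_1(g_s,\hat h)=q(\hat e_s,\hat m)=0$, so $q_1(g_s,g_s)\le0$ by (H1). Expand $q_1(F_s,F_s)$ by \eqref{eq:local} in the equality
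\[
0=q_1(g_s,g_s)+q_1(F_s,F_s).
\]
All the terms are non-positive, so they all vanish. This gives $\hat m\cdot\hat h^{n-3}\cdot Z_s=0$. As $\hat h$ is big on $Z_s$, the class $\hat m$ is trivial on $Z_s$.

\emph{Step 2: density.}
For $\delta>0$, let $T_\delta$ be the set of $s\notin\Sigma$ such that
\[
\mu_{Z_s}(F_s)\,(\hat h^{n-2}\cdot Z_s)\ge\delta\qquad\text{and}\qquad A^{n-2}\cdot Z_s\le1/\delta.
\]
Since $\C^2$ is not a countable union of curves, we can fix $\delta$ such that $T_\delta$ is Zariski dense. We claim that the union of the $Z_s$, $s\in T_\delta$, is Zariski dense in $Y$. Suppose that it is contained in a reduced divisor $B$.

Let $k\ge1$. On the blow-up of $\p^2$ at $k^2$ distinct points, consider the class $(k+1)L-\sum E_i$, where $L$ is a line. It is ample when the points form the complete intersection of two curves of degree $k$, because the blow-up then embeds in $\p^2\times\p^1$ and the class is the restriction of $\mathcal O(1,1)$. Ampleness is an open condition, so it also holds for some $s_1,\dots,s_{k^2}\in T_\delta$. Therefore
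\[
\theta=(k+1)\hat\ell-\sum_i\hat e_{s_i}
\]
is nef. We apply Lemma~\ref{lem:bezout} to it, with $F=\sum F_{s_i}$. Since $\mu_Z$ is additive and non-negative on each $F_{s_i}$, the left-hand side is at least $k^2\delta$, whether or not the $Z_{s_i}$ are distinct. Using \eqref{eq:radical} on the right-hand side we obtain
\[
k^2\delta\le(k+1)\,\hat\ell\cdot B\cdot\hat h^{n-2}.
\]
This is absurd for large $k$, and the claim follows.

The $Z_s$ with $s\in T_\delta$ have bounded degree, so they belong to finitely many irreducible families of subvarieties. One of these families has dense union. The number $\hat m\cdot A^{n-3}\cdot Z$ is constant in that family, hence zero. So the nef classes $\hat P_1$ and $\hat P_j$ are trivial on all its members.
\end{proof}

\begin{lemma}\label{lem:divisors}
The class $\hat P_1$ is trivial on uncountably many prime divisors of $Y$.
\end{lemma}

\begin{proof}
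Let $B$ be a countable union of divisors in $Y$. We construct a prime divisor $D\not\subset B$ on which $\hat P_1$ is trivial.

Let $W$ be a very general member of the family given by Lemma~\ref{lem:cover} for $j=3$. We first check that $\hat P_2$ is not trivial on $W$. The nef class $\hat P_1+\dots+\hat P_n$ is big, hence big on $W$. If $\hat P_2$ were trivial on $W$, we would get
\[
(\hat P_4+\dots+\hat P_n)^{n-2}\cdot W>0.
\]
For $n=3$ the sum is empty. For $n>3$, each monomial in the expansion contains a square $\hat P_i^2\equiv0$. Its product with $W$ vanishes, because $W$ is a component of a proper intersection of two ample divisors. In both cases this is a contradiction.

Let $\Gamma\subset W$ be a very general complete intersection curve. Then $\Gamma$ passes through a very general point of $Y$, so $\Gamma\not\subset B$, and
\[
\hat P_1\cdot\Gamma=0,\qquad\hat P_2\cdot\Gamma>0.
\]
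Now take the family given by Lemma~\ref{lem:cover} for $j=2$. Lift $\Gamma$ to a curve in its total space, pull the family back to this curve, then compactify and resolve. We obtain a smooth variety $V$ of dimension $n-1$, with morphisms $V\to C$ onto a curve and $\psi\colon V\to Y$. A general fibre of $V\to C$ is sent birationally onto a member $Z$ of the family, and some curve $\Gamma'\subset V$ dominating $C$ is sent onto $\Gamma$.

Since $\hat P_2$ is trivial on $Z$, we have $\Gamma\not\subset Z$. So $D=\psi(V)$ is a prime divisor, and it is not contained in $B$. The nef class $\psi^*\hat P_1$ is trivial on a general fibre of $V\to C$. By (H2) it is a multiple of the class of a fibre. It has degree zero on $\Gamma'$, so it vanishes, and $\hat P_1$ is trivial on $D$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:pencils}]
By Lemma~\ref{lem:divisors} there are three distinct prime divisors $D_1,D_2,D_3$, with the same numerical class, on which $\hat P_1$ is trivial. For the form in (H2), this class has non-negative square and is orthogonal to the non-zero nef class $\hat P_1$. So it is proportional to $\hat P_1$ and has square zero. Thus $D_i\cdot D_j\cdot A^{n-2}=0$, and the $D_i$ are pairwise disjoint. By Theorem~\ref{thm:Totaro}, $\hat P_1$ is a positive multiple of the fibre class of a morphism onto a curve. We take for $x'$ any non-constant function on that curve.
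\end{proof}

\section{From pencils to field homomorphisms}\label{sec:field}

In this section $k$ is an algebraically closed field of characteristic zero, and $K$ is a function field of dimension $n\ge3$ over $k$. Given finitely many elements of $K$, we call $z\in K$ \emph{generic} if it is transcendental over $k(x,y)$ for any two of these elements $x,y$. Generic elements exist, because $K$ is not a finite union of proper $k$-subspaces.

\subsection{Linear representations of algebraic dependence}

\begin{proposition}\label{pro:field}
Let $L$ be a field and $\Omega$ an $L$-vector space. Suppose that we are given a line $[x]\subset\Omega$ for each $x\in K\smallsetminus k$, in such a way that two or three elements are independent if and only if their lines are linearly independent. Then there exist a field homomorphism $\sigma\colon K\to L$ and an additive map $\omega\colon K\to\Omega$ such that $\omega(k)=0$, the vector $\omega(x)$ spans $[x]$ for $x\notin k$, and
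\[
\omega(xy)=\sigma(y)\omega(x)+\sigma(x)\omega(y)\qquad\text{for all } x,y\in K.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $\omega$.}
If $x,y$ are independent, the lines $[x]$, $[y]$, $[x-y]$ are distinct and coplanar. So there is a unique isomorphism $\iota_{yx}\colon[x]\to[y]$ such that $\alpha-\iota_{yx}(\alpha)\in[x-y]$ for all $\alpha\in[x]$. Its inverse is $\iota_{xy}$.

Let $x,y,z$ be independent and $\alpha\in[x]$. The vector $\alpha-\iota_{zy}\iota_{yx}(\alpha)$ lies in the two planes $[x-y]+[y-z]$ and $[x]+[z]$. These planes are distinct and both contain $[x-z]$. Hence $\iota_{zy}\iota_{yx}=\iota_{zx}$.

Consider the graph with vertex set $K\smallsetminus k$ whose edges are the independent pairs. It is connected, and every closed path is filled by independent triples, obtained by joining its edges to a generic $z$. So we can choose generators $\omega(x)\in[x]$ compatible with all the $\iota_{yx}$, which means that
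\[
\omega(x)-\omega(y)\in[x-y]\qquad\text{for independent } x,y.
\]
Applying this to the pairs $(x,y)$ and $(x,x-y)$, we see that $\omega(x)-\omega(y)-\omega(x-y)$ lies in $[x-y]\cap[y]=0$. So $\omega$ is additive on independent pairs.

For $c\in k$ we have $[x+c]=[x]$ and $[x+c-y]=[x-y]$, hence $\omega(x+c)=\omega(x)$. We set $\omega(c)=0$. Then $\omega(u+v)=\omega(u)+\omega(v)$ whenever $v$ is transcendental over $k(u)$. For arbitrary $u,v$ and generic $z$ this gives
\begin{equation}\label{eq:generic}
\omega(u+v)+\omega(z)=\omega(u+v+z)=\omega(u)+\omega(v+z)=\omega(u)+\omega(v)+\omega(z),
\end{equation}
so $\omega$ is additive.

The same argument applies to the multiplicative group, with $x/y$ in place of $x-y$. It gives a group homomorphism $\eta\colon K^*\to\Omega$ such that $\eta(k^*)=0$ and $\eta(x)$ spans $[x]$ for $x\notin k$.

\emph{Step 2: the ratio of $\omega$ and $\eta$.}
For $x\notin k$, define $s(x)\in L^*$ by $\omega(x)=s(x)\eta(x)$. Let $x,y,z$ be independent. The equality $\omega(zx)+\omega(zy)=\omega(z(x+y))$ reads
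\begin{multline*}
s(zx)\bigl(\eta(z)+\eta(x)\bigr)+s(zy)\bigl(\eta(z)+\eta(y)\bigr)\\
=s(zx+zy)\Bigl(\eta(z)+\frac{s(x)\eta(x)+s(y)\eta(y)}{s(x+y)}\Bigr).
\end{multline*}
Comparing the coefficients of $\eta(x)$, $\eta(y)$ and $\eta(z)$, we get
\begin{equation}\label{eq:s}
\frac{s(zx)}{s(x)}=\frac{s(zy)}{s(y)},\qquad s(zx)+s(zy)=s(zx+zy).
\end{equation}
By the first equality, used with $y$ generic, the ratio $r(z)=s(zx)/s(x)$ does not depend on the element $x$ independent of $z$. We have $r(z)s(x)=s(zx)=r(x)s(z)$, so $s/r$ is constant on $K\smallsetminus k$. Rescaling $\eta$, we may assume that $s=r$. Then $s$ is multiplicative on independent pairs. It is also additive on them by \eqref{eq:s}, since any independent pair can be written $(zx,zy)$ with $x,y,z$ independent.

\emph{Step 3: construction of $\sigma$.}
Set $\sigma(0)=0$. For $u\in K^*$ set $\sigma(u)=s(ux)/s(x)$, where $x$ is transcendental over $k(u)$. For $u\notin k$ this is $s(u)$. For $u\in k^*$ it is also well defined, because $s(ux)s(y)=s(uxy)=s(x)s(uy)$ for independent $x,y$.

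Writing $s(uvx)/s(x)$ as the product of $s(uvx)/s(vx)$ and $s(vx)/s(x)$, with $x$ generic, shows that $\sigma$ is multiplicative. For $u,v\in K$ and $x$ generic, each of $ux$, $vx$, $(u+v)x$ is zero or non-constant. The computation \eqref{eq:generic} therefore applies to $\sigma$ and to the pair $(ux,vx)$. It gives $\sigma(ux+vx)=\sigma(ux)+\sigma(vx)$, so $\sigma$ is additive. Finally $\omega=\sigma\eta$ on $K^*$, which yields the product rule.
\end{proof}

\subsection{Lines of differentials}

We now take for $(L,\Omega,d)$ either a function field over $\C$ with its module of differentials and the derivation $d\colon L\to\Omega$, or an ultraproduct of such triples. The second case is only needed for Theorem~\ref{thm:B}. In both cases the following holds for $u,v,w\in L$ and $a,b\in L^*$:
\begin{equation}\label{eq:ratio}
\begin{gathered}
\text{if $du,dv$ are linearly independent and $a\,du+b\,dv\in L\,dw$,}\\
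\text{then } d(a/b)\in L\,du+L\,dv.
\end{gathered}
\end{equation}
Indeed, in a function field the hypothesis implies that $w$ is algebraic over $\C(u,v)$. Differentiating its minimal polynomial shows that $a/b\in\C(u,v,w)$, so $a/b$ is algebraic over $\C(u,v)$ too. The statement \eqref{eq:ratio} then passes to ultraproducts.

\begin{lemma}\label{lem:dsigma}
In Proposition~\ref{pro:field}, assume that each line is of the form $[x]=L\,dx'$ with $x'\in L$. Then there is $\lambda\in L$ such that $d\sigma(x)=\lambda\,\omega(x)$ for all $x\in K$.
\end{lemma}

\begin{proof}
Let $x,y$ be independent, and write $\omega(x)=a\,dx'$ and $\omega(y)=b\,dy'$. Apply \eqref{eq:ratio} to $\omega(x+y)$ and to $\omega(xy)$. We find that the differentials of $a/b$ and of $\sigma(y)a/(\sigma(x)b)$ lie in $[x]+[y]$. Hence so does $d\sigma(y/x)$.

Let $u\notin k$, and choose $x,z$ such that $u,x,z$ are independent. Taking $y=ux$ gives $d\sigma(u)\in[x]+[u]$. Likewise $d\sigma(u)\in[z]+[u]$. So $d\sigma(u)=\lambda_u\omega(u)$ for some $\lambda_u\in L$. Both $d\sigma$ and $\omega$ are additive, hence $\lambda_u=\lambda_{u+v}=\lambda_v$ for independent $u,v$. So $\lambda_u$ does not depend on $u$. The formula extends to constants by additivity.
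\end{proof}

\begin{remark}\label{rem:linear}
The case $\lambda=0$ does occur. Take $K=\C(x_1,\dots,x_n)$ and $L=\C(y_1,\dots,y_n)$. Choose an abstract field embedding $\sigma\colon K\to\C$, and put
\[
u'=\sum_i\sigma(\partial u/\partial x_i)\,y_i.
\]
The map $u\mapsto u'$ preserves dependence and independence, but it replaces every pencil by a pencil of parallel hyperplanes.
\end{remark}

\subsection{Excluding the linear case}

The next lemma shows that degrees detect the situation of Remark~\ref{rem:linear}. A \emph{first integral} of a non-zero rational $1$-form is a non-constant rational function whose differential is proportional to the form.

\begin{lemma}\label{lem:web}
Let $\alpha,\beta,\gamma$ be rational $1$-forms on a variety $Y$, linearly independent over $\C(Y)$, and let $a\ne b$ be in $\C^*$. Assume that
\[
\alpha,\quad\beta,\quad\alpha+\beta,\quad\alpha+2\beta,\quad a\alpha+b\beta
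\]
have first integrals $u_1,\dots,u_5$, and that $\gamma$, $\alpha+\gamma$ and $\beta+\gamma$ also have first integrals. Complete $u_1,u_2$ to a transcendence basis by $w_3,\dots,w_n$, and put $D_{ij}=\deg(u_i,u_j,w_3,\dots,w_n)$. Then
\[
D_{13}D_{24}=D_{14}D_{23}\quad\Longrightarrow\quad D_{12}D_{35}=D_{13}D_{25}.
\]
\end{lemma}

\begin{proof}
Neither equality is affected if we replace $Y$ by a generically finite cover. The same is true if we replace some $u_i$ by another first integral, since this only rescales $P_{u_i}$.

Write $\alpha=A_1\,du_1$, $\beta=A_2\,du_2$ and $\gamma=A_3\,dw$. By \eqref{eq:ratio}, the functions $A_1/A_2$, $A_1/A_3$ and $A_2/A_3$ are algebraic over $\C(u_1,u_2)$, $\C(u_1,w)$ and $\C(u_2,w)$ respectively. Take a place of $\overline{\C(u_1,u_2,w)}$ which is the identity on $\overline{\C(u_1,u_2)}$ and sends $w$ to a general constant. For $i=1,2$ it sends $A_i/A_3$ to a finite non-zero element $B_i$, algebraic over $\C(u_i)$, and we have $A_1/A_2=B_1/B_2$.

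We pass to a cover on which the $B_i$ are defined, and multiply $\alpha$ and $\beta$ by a common function. We may thus assume that $Y$ is smooth, that all the $u_i$ and $w_i$ are morphisms to $\p^1$, and that
\[
\alpha=p_1^*\alpha_0,\qquad\beta=p_2^*\beta_0.
\]
Here $p_i\colon Y\to C_i$ is a morphism onto a smooth curve through which $u_i$ factors, and $\alpha_0,\beta_0$ are rational $1$-forms.

For $j=1,2$, let $\Gamma_j$ be a general fibre of $(u_{2+j},w_3,\dots,w_n)$. It is a smooth curve, possibly disconnected, on which $p_1$ and $p_2$ are finite, and
\begin{equation}\label{eq:curve}
p_1^*\alpha_0=-j\,p_2^*\beta_0\qquad\text{on }\Gamma_j.
\end{equation}
The hypothesis $D_{13}/D_{23}=D_{14}/D_{24}$ says that the ratio $r=\deg(p_1|_{\Gamma_j})/\deg(p_2|_{\Gamma_j})$ is the same for $j=1$ and $j=2$.

Let $R$ denote the sum of the absolute values of the residues of a form. Pulling back by a finite map multiplies $R$ by the degree. So \eqref{eq:curve} gives $rR(\alpha_0)=jR(\beta_0)$ for $j=1,2$, and all residues vanish. The forms then define classes in $H^1(C_i,\C)$. The square of the Hodge norm of a class is also multiplied by the degree under pull-back, so $r\|\alpha_0\|^2=j^2\|\beta_0\|^2$ for $j=1,2$. Hence both classes vanish, and $\alpha=dU$, $\beta=dV$ for rational functions $U,V$.

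We may now take $(u_1,u_2,u_3,u_5)=(U,V,U+V,aU+bV)$. Any two of these generate the field $\C(U,V)$, so $D_{12}=D_{35}=D_{13}=D_{25}$.
\end{proof}

\begin{remark}\label{rem:five}
Let $x,y,x_3,\dots,x_n$ be a transcendence basis of $K$. Form the numbers $D_{ij}$ from the five functions
\[
x,\quad y,\quad x+y,\quad x+2y,\quad xy,
\]
with $w_i=x_i$. Then $D_{12},D_{13},D_{14},D_{23},D_{24},D_{25}$ are all equal, while $D_{35}=2D_{12}$. So the first equality of Lemma~\ref{lem:web} holds and the second fails. This remains true if each $D_{ij}$ is multiplied by $c_0c_ic_j$, for any positive numbers $c_0,\dots,c_5$.
\end{remark}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:A}}

Put $K=\C(X)$, $L=\C(Y)$ and $\Omega=\Omega_{L/\C}$. For each non-constant $x\in K$, choose $x'$ as in Proposition~\ref{pro:pencils} and set $[x]=L\,dx'$. By \eqref{eq:indep}, up to $n$ functions are independent if and only if their lines are linearly independent. Proposition~\ref{pro:field} and Lemma~\ref{lem:dsigma} provide $\sigma$, $\omega$ and $\lambda$.

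\emph{The dominant map.}
Suppose that $\lambda=0$, so that $\sigma(K)\subset\C$. Choose a transcendence basis $x,y,x_3,\dots,x_n$ of $K$ and put
\begin{equation}\label{eq:data}
\alpha=\omega(x),\quad\beta=\omega(y),\quad\gamma=\omega(x_3),\quad a=\sigma(y),\quad b=\sigma(x).
\end{equation}
Each form $\omega(u)$ has the first integral $u'$, and $\omega(xy)=a\alpha+b\beta$. So Lemma~\ref{lem:web} applies, with $w_i=x_i'$. As $\Phi$ is a similarity, the numbers $D_{ij}$ on $Y$ are those of Remark~\ref{rem:five}, up to factors $c_0c_ic_j$. This is a contradiction.

Therefore $\lambda\ne0$. Since $\omega$ vanishes on constants, $\sigma$ restricts to an embedding $\tau\colon\C\to\C$. For $x\notin\C$, the function $\sigma(x)$ is non-constant and algebraic over $\C(x')$. So $\sigma$ sends a transcendence basis of $K$ to a transcendence basis of $L$. It thus defines a dominant rational map $f\colon Y\rat X^\tau$.

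\emph{Comparison on pencils.}
For each non-constant $x$ we have
\[
\Phi(P_x)=c_xP_{\sigma(x)}=c_xf^*(P_x^\tau)
\]
with $c_x>0$. Taking the product over a transcendence basis gives $c_{x_1}\cdots c_{x_n}\deg f=\kappa$. Any two non-constant functions can be completed to transcendence bases by the same $n-1$ functions. So $c_x=c$ does not depend on $x$, and $c^n\deg f=\kappa$.

\emph{Comparison on all classes.}
Let $h$ be the class of a very ample line bundle on a model $X_1$ of $X$. Put $u=\Phi(h)$ and $v=c\,f^*(h^\tau)$. These classes are nef, and $u^n=v^n=\kappa h^n>0$. Choose a model $Y_1$ such that $u\in N^1(Y_1)$ and $f\colon Y_1\to X_1^\tau$ is a morphism.

Let $x_1,\dots,x_{n-1}$ be quotients of general sections of the line bundle. General members of these $n-1$ pencils meet along a curve with no component in any of the base loci. So $P_{x_1}\cdots P_{x_{n-1}}$ and $h^{n-1}$ have the same product with every class of $N^1(X_1)$. The same holds on $Y_1$ for the pulled-back pencils. Indeed, this is again a non-empty open condition on the sections, and the sections defined over $\tau(\C)$ are Zariski dense. We obtain
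\[
u\cdot v^{n-1}=\Phi(h)\cdot\Phi(P_{x_1})\cdots\Phi(P_{x_{n-1}})=\kappa\,h\cdot P_{x_1}\cdots P_{x_{n-1}}=\kappa h^n.
\]
By Theorem~\ref{thm:BFJ}, $u=v$. The classes $h$ span $N(X)$, so $\Phi(a)=c\,f^*(a^\tau)$ for all $a$.

\emph{Uniqueness.}
Let $\sigma_1,\sigma_2\colon K\to L$ come from two triples inducing $\Phi$. For $x\notin\C$ the classes $P_{\sigma_1(x)}$ and $P_{\sigma_2(x)}$ are proportional, hence so are the differentials of $\sigma_1(x)$ and $\sigma_2(x)$. As in Lemma~\ref{lem:dsigma}, additivity gives $d\sigma_1=\lambda\,d\sigma_2$ for a single $\lambda\in L^*$. In the same way, multiplicativity gives $d\sigma_1/\sigma_1=\mu\,d\sigma_2/\sigma_2$ for a single $\mu\in L^*$. So $\sigma_1=(\lambda/\mu)\sigma_2$ on $K\smallsetminus\C$. Evaluating at $x$ and $x^2$ shows that $\lambda=\mu$. Thus $\sigma_1=\sigma_2$, and this determines $\tau$, $f$ and $c$.\qed

\subsection{Proof of Theorem~\ref{thm:B}}

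Let $K=\Qb(X)$. Write $K\smallsetminus\Qb$ as an increasing union of finite sets $S_1\subset S_2\subset\cdots$, where $S_1$ generates $K$. The functions in $S_r$ map $X$ birationally onto a subvariety of $(\p^1)^{S_r}$. Let $\xi_r$ be its class. We show that $\xi_r$ has the second property for some $r$.

Suppose not. Then for each $r$ there is a complex subvariety $Y_r$ of class $\kappa_r\xi_r$, with $\kappa_r>0$, which dominates no conjugate of $X$. For $x\in S_r$, let $x'_r$ be the corresponding coordinate on $Y_r$. The degree of any $n$ of these coordinates is $\kappa_r$ times the degree of the corresponding elements of $S_r$. On both varieties, a set of coordinates is independent if and only if it is contained in a set of $n$ coordinates of positive degree. So $x\mapsto x'_r$ preserves dependence and independence on $S_r$.

Fix a non-principal ultrafilter on the set of indices $r$, and let $(L,\Omega,d)$ be the ultraproduct of the fields $L_r=\C(Y_r)$ with their differentials. Each $x\in K\smallsetminus\Qb$ defines an element $x'=(x'_r)_r\in L$. The lines $[x]=L\,dx'$ satisfy the hypotheses of Proposition~\ref{pro:field} and Lemma~\ref{lem:dsigma}, which provide $\sigma$, $\omega$ and $\lambda$.

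Suppose that $\lambda=0$, and consider the data \eqref{eq:data}. We have $da=db=0$, so the components of $a$ and $b$ are distinct non-zero constants for almost all $r$. The hypotheses of Lemma~\ref{lem:web} are finitely many conditions of linear dependence or independence. Hence they hold on $Y_r$ for almost all $r$, with coordinates $u'_r$ as first integrals. The numbers $D_{ij}$ on $Y_r$ are $\kappa_r$ times those of Remark~\ref{rem:five}, which is a contradiction. So $\lambda\ne0$.

Choose a number field $k_0$ over which $X$ is defined. Let $R\subset K$ be the coordinate ring of an affine open subset over $k_0$, and let $x_1,\dots,x_n\in R$ be a transcendence basis. The $\Q$-algebra $R$ is finitely presented, so $\sigma|_R$ is induced by homomorphisms $\sigma_r\colon R\to L_r$ defined for almost all $r$. We have $\sigma_r(k_0)\subset\C$, so $\sigma_r$ is a rational map from $Y_r$ to a conjugate of $X$. The forms $d\sigma(x_i)=\lambda\omega(x_i)$ are linearly independent, hence so are the $d\sigma_r(x_i)$ for almost all $r$. For such $r$ the rational map is dominant, contrary to the choice of $Y_r$.\qed

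\subsection{Proof of Theorem~\ref{thm:C}}

Unirationality is unchanged by isomorphisms and by extensions of algebraically closed ground fields. So $X$ is unirational if and only if $X^\tau$ is.

If $f\colon\p^n\rat X$ is dominant, then $(\deg f)^{-1/n}f^*$ preserves nefness and intersection numbers. The converse follows from Theorem~\ref{thm:A} with $Y=\p^n$. The two implications of the last assertion are the two parts of Theorem~\ref{thm:B}.\qed

\section{Complements}

\subsection{Groups of birational transformations}

By Theorem~\ref{thm:A}, the self-maps of $\Nef(\p^n)$ that preserve intersection numbers correspond to the pairs $(\tau,f)$, where $f$ is a dominant rational self-map of $\p^n$. The Cremona group consists of the pairs with $\tau=\mathrm{id}$ and $\deg f=1$. The uniqueness statement also gives an equivariant version.

\begin{corollary}
Let a group $G$ act birationally on varieties $X$ and $Y$ of dimension $n\ge3$. There is a $G$-equivariant similarity $\Nef(X)\to\Nef(Y)$ if and only if, for some $\tau$, there is a $G$-equivariant dominant rational map $Y\rat X^\tau$.
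\end{corollary}

\begin{proof}
An equivariant map induces an equivariant similarity. Conversely, let $(\tau,f,c)$ be the triple attached to an equivariant similarity, and let $g\in G$. The triples $(\tau,f\circ g,c)$ and $(\tau,g^\tau\circ f,c)$ induce the same similarity, so they are equal.
\end{proof}

\subsection{Surfaces}\label{sec:surfaces}

The space $N(\p^2)$ has an orthogonal basis formed by the class $L$ of a line and the exceptional classes $E_p$, where $p$ runs over the proper and infinitely near points of the plane. To these points assign proper points $\varphi(p)\in\C^2$ whose coordinates, taken together, are algebraically independent over $\Q$. The linear map
\[
L\mapsto L,\qquad E_p\mapsto E_{\varphi(p)}
\]
preserves intersection numbers. It also preserves nefness, because a class which is nef on one iterated blow-up is nef on the generic one.

However, take three collinear points $p_1,p_2,p_3$. The effective class $L-\sum E_{p_i}$ is sent to a class which is negative on the nef class $2L-\sum E_{\varphi(p_i)}$, and so is not pseudo-effective. This similarity is therefore not of the form given by Theorem~\ref{thm:A}. The proof breaks down in Section~\ref{sec:pencils}: on a surface the subvarieties $Z_s$ are points, and every class is trivial on a point.

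\end{document}
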